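# A polynomial-time 15/4-approximation for restricted max-min fair allocation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time 15/4-approximation algorithm for restricted max-min fair allocation, also called the restricted Santa Claus problem. The best previous ratio for finding an allocation, in either polynomial or quasi-polynomial time, was $4+\epsilon$.

## 1. Introduction

An instance has a set $P$ of players and a set of indivisible items. Let $n$ be the total number of players and items. Item $i$ has a positive integer value $v_i$, and player $p$ desires a set $D_p$ of items. A solution gives the players disjoint sets of desired items. Its value is the least total value that any player receives, and $\mathrm{OPT}$ is the largest value of a solution.

**Previous algorithms.** Poláček and Svensson [PS] turned the local search of Asadpour, Feige and Saberi [AFS] into a $(4+\epsilon)$-approximation running in time $n^{O(\epsilon^{-1}\log n)}$. Annamalai, Kalaitzis and Svensson [AKS] obtained ratio $12.33$ in polynomial time. The best known polynomial-time ratio is $4+\epsilon$, due to Cheng and Mao [CM19] and to Davies, Rothvoss and Zhang [DRZ]. Achieving a ratio below $2$ is NP-hard [BD].

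**Previous estimates.** Better bounds are known on the integrality gap of the configuration LP of Bansal and Sviridenko [BS]: $3.834$ [CM18, JR], $3.808$ [CM19], $3.534$ [HS], and most recently $3.4$ [BH]. These bounds let one estimate the number $\mathrm{OPT}$. None comes with an efficient algorithm for finding a solution; see Table 1 of [BH].

We break the factor-4 barrier for finding a solution.

> **Theorem 1.** There is a deterministic polynomial-time algorithm that, for every instance of restricted max-min fair allocation, finds a solution of value at least $\frac{4}{15}\mathrm{OPT}$.

The guarantee is relative to $\mathrm{OPT}$, and we claim no new bound on the integrality gap. The exponent in the running time is a very large absolute constant.

**The idea.** Scale values so that each player needs value $1$. Alternating-tree algorithms pair a bundle they wish to add with a bundle that blocks it. Together the two can have value almost $3$. A player can also be stuck while value almost $1$ is still available to it. This gives the factor $4$.

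The only pairs of value above $5/2$ have the form $\{a,b\},\{b,c\}$. For such pairs we introduce *probes*, which try to free further items that complete $a$ and $c$ to two separate bundles. A successful probe makes progress. When no probe exists, $a$ or $c$ is inefficient at obstructing the optimal solution, and this pays for the excess value of the pair. Probes can rearrange the search structure over long distances, so we measure progress by a family of submodular potentials instead of by layers.

**Borrowed ideas.** We use:

- Haxell's alternating trees [H, AFS];
- geometric growth of the search structure [PS];
- lazy updates and oversized candidate bundles [AKS];
- limited blocking [CM19];
- the matroid formulation of [DRZ], with a recursion in the spirit of [BLMRS];
- capped item values in the analysis [CM18, JR].

The special role of two-item bundles is also exploited in [BH].

**Standard tools** (see [S]). Submodular function minimization and matroid intersection take polynomial time. We also use the deficiency form of Rado's theorem. For a matroid with rank function $\rho$ and a finite family of sets $(F_Q)_{Q\in X}$, the largest independent set of distinct representatives of a subfamily has size
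$$\min_{Y\subseteq X}\Big[\rho\Big(\bigcup_{Q\in Y}F_Q\Big)+|X\setminus Y|\Big].$$

We write $A+p$ for $A\cup\{p\}$ and $A-p$ for $A\setminus\{p\}$.

## 2. Reduction to an augmentation theorem

Fix the constants
$$\gamma=10^{-4},\qquad \theta=\tfrac78+2\gamma,\qquad h=\tfrac52+2\gamma,\qquad \lambda=1.17 .$$
Let $\xi\le 1/4$ be a sufficiently small positive constant with $1/\xi$ an integer. It is fixed in Lemma 9. Put
$$\beta=\gamma\xi,\qquad \varepsilon=\gamma\xi^2,\qquad \eta=\gamma\xi\varepsilon/150 .$$

Suppose we are given a guess $T$ with $0<T\le \mathrm{OPT}$. Scale values so that $T=15/4$. An item is *fat* if its value is at least $1$, and *thin* otherwise.

The sets of players that can be matched to distinct desired fat items form a transversal matroid. Let $\mathcal M$ be its dual, with rank function $r$. Independence and span refer to $\mathcal M$ unless stated otherwise. The complement of a basis of $\mathcal M$ can be matched to fat items. It therefore suffices to give thin items of value at least $1$ to every player of some basis.

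In an optimal solution, the players who receive no fat item contain a basis $B^*$. From now on we consider only thin items. Round their values down to multiples of $\gamma/n$, and discard items of value zero. There are then pairwise disjoint sets
$$C_p\subseteq D_p\quad\text{with}\quad v(C_p)\ge \tfrac{15}4-\gamma\qquad(p\in B^*).$$

A *bundle* of $p$ is an inclusion-minimal subset of $D_p$ of value at least $1$. It has at least two items and value below $2$, and its proper subsets have value below $1$. By averaging,

$$\text{a minimal set of value at least }\tau\text{ with }\ell\ge2\text{ items has value below }\tfrac{\ell}{\ell-1}\tau. \tag{1}$$

An *allocation* is an independent set $I$ of players with one bundle for each of them, these bundles being pairwise disjoint. Its *deficiency* is $r(P)-|I|$.

Define the capped values $z_i=\min\{v_i,\theta\}$. For a set $W$ of items, let
$$L(W)=\sum_{p\in B^*}\min\{h,\ z(C_p\cap W)\}.$$
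This measures how much $W$ obstructs the optimal solution. The basis $B^*$, the sets $C_p$ and the function $L$ are used only in the analysis.

Call a pair $(W_0,I_0)$ *legal* if $I_0$ is an allocation that uses no item of $W_0$, its deficiency $k$ is positive, and $L(W_0)\le(h-\gamma)k$.

> **Theorem 2.** There is a polynomial-time procedure $\mathrm{Augment}$ that, given a legal pair $(W_0,I_0)$ of deficiency $k$, returns an allocation $I$ that avoids $W_0$ and satisfies $I_0\subseteq\operatorname{span}(I)$ and $|I|\ge|I_0|+\xi k$.

*Proof of Theorem 1 from Theorem 2.* The pair $(\emptyset,I_0)$ is legal whenever $I_0$ is not a basis. Starting from the empty allocation, at most $n$ calls therefore produce a basis. This gives a solution of value at least $4T/15$ in the original units.

Run binary search over integers $T$. Count a run as a failure if it exceeds the time bound or does not produce such a solution. Every $T\le\mathrm{OPT}$ succeeds, so the search ends with a successful $T\ge\mathrm{OPT}$. ∎

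The rest of the paper proves Theorem 2. Fix a legal pair $(W_0,I_0)$ of deficiency $k$. The procedure is recursive, and Lemma 9 shows that its recursive calls are legal and have deficiency greater than $k$. Deficiencies are at most $n$. By downward induction on $k$, we may thus assume that these calls terminate and return correct answers.

## 3. States and potentials

A *block* $Q$ is a pair of intersecting bundles that belong to two different players. These players are its *ends*, and $\partial Q$ is the set of ends. One end is designated the *holder*. For a set $Y$ of blocks, put $\partial Y=\bigcup_{Q\in Y}\partial Q$.

A *state* consists of an allocation $I$, whose bundles are called *plain*, and a set $X$ of blocks. The item sets of the plain bundles and of the blocks are pairwise disjoint and avoid $W_0$. A player may be an end of several blocks and may also lie in $I$. With $J$ the set of holders, we maintain the invariant
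$$I_0\subseteq\operatorname{span}(I\cup J). \tag{$*$}$$
The initial state has $I=I_0$ and no blocks.

For $t\in\{0,1,\xi,\xi^2,\dots\}$ and $A,Z\subseteq P$, define
$$\varphi_t(Z)=r(I\cup Z)+(1+t)\,\big|\{Q\in X:\partial Q\not\subseteq Z\}\big|,\qquad R_t(A)=\min_{Z\supseteq A}\varphi_t(Z),$$
$$\nu=R_0(\emptyset),\qquad \Psi_t(A)=R_t(A)+2\nu .$$

The function $\varphi_t$ is submodular. Hence $R_t$ is monotone, submodular and computable in polynomial time. The definitions give
$$R_t(\emptyset)=\min_{Y\subseteq X}\big[r(I\cup\partial Y)+(1+t)|X\setminus Y|\big], \tag{2}$$
$$R_t(A+p)\le R_t(A)+1,\qquad R_t(A)-R_t(\emptyset)\le r(I\cup A)-|I|. \tag{3}$$
In particular, $R_0-\nu$ is the rank function of a matroid on $P$.

A player $p$ is *$t$-active* if $R_t(\{p\})>R_t(\emptyset)$. For $t>0$, all values of $R_t$ are multiples of $t$, so the difference is then at least $t$. The $t$-inactive players form the largest minimizer of $\varphi_t$. They include all of $\operatorname{span}(I)$.

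An allocation is *extracted* from the state if it consists of all plain bundles and at most one bundle from each block.

**Lemma 3.** The maximum size of an extracted allocation is $\nu$. One that has size $\nu$ and spans $I_0$ can be found in polynomial time.

*Proof.* The first claim follows from (2) and Rado's theorem in $\mathcal M/I$. Find a maximum extracted allocation $M$ by matroid intersection.

Suppose that the holder $y$ of a block $Q$ is not spanned by $M$. By maximality, $M$ uses the other bundle of $Q$. Replace that bundle by the bundle of $y$. This preserves independence and size, and increases the number of blocks used through their holders. When no such step is possible, $M$ spans $I\cup J$, and hence spans $I_0$ by $(*)$. ∎

The next lemma does not assume $(*)$.

**Lemma 4.** Suppose $R_0(A\cup A')=R_0(A)$.

1. For every $t$ and every $F\supseteq A$, we have $R_t(F\cup A')=R_t(F)$. In particular, every $t$-active player is $0$-active.
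2. In polynomial time we can change the holders so that the new holder set $J'$ satisfies $J\cup A'\subseteq\operatorname{span}(I\cup A\cup J')$.

*Proof.* Choose $Z_0\supseteq A\cup A'$ with $\varphi_0(Z_0)=R_0(A)$. For every $Z\supseteq A$,
$$\varphi_t(Z\cup Z_0)-\varphi_t(Z)\le\varphi_0(Z\cup Z_0)-\varphi_0(Z)\le\varphi_0(Z_0)-\varphi_0(Z\cap Z_0)\le0 .$$
This proves part 1. Its last sentence is the case $A=F=\emptyset$.

For part 2, let $Y$ be the set of blocks with both ends in $Z_0$. For each $Y'\subseteq Y$, the inequality $\varphi_0(A\cup\partial Y')\ge\varphi_0(Z_0)$ gives
$$r(I\cup A\cup\partial Y')+|Y\setminus Y'|\ge r(I\cup Z_0).$$
By Rado's theorem in $\mathcal M/(I\cup A)$, we can choose one end of each block of $Y$ so that these ends, together with $I\cup A$, span $Z_0$. Make them the holders. Both $A'$ and all replaced holders lie in $Z_0$. ∎

### Operations

An operation on the state is *safe* if it preserves $(*)$ and decreases neither $\nu$ nor any value $\Psi_t(A)$.

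For example, it is safe to replace $I$ by an allocation that spans $I$ and avoids $W_0$ and the blocks. Indeed, this decreases no value $\varphi_t(Z)$.

**Lemma 5 (insertion).** Let $p$ be $t$-active. Let $e$ be a bundle of $p$ that avoids $W_0$ and the blocks and meets at most one plain bundle. *Insert* $e$ as follows.

- If $e$ meets no plain bundle, make it plain.
- If $e$ meets the plain bundle $f$ of a player $q$, remove $q$ from $I$ and create the block $\{e,f\}$ with holder $q$.

Insertion is safe and increases $R_t(\emptyset)$ by at least $t$.

*Proof.* Since $p\notin\operatorname{span}(I)$, the result is a state, and $(*)$ is clearly preserved. Consider any parameter $\tau$. In the first case, the new value of $R_\tau(A)$ is the old value $R_\tau(A+p)$.

In the second case, $\varphi_\tau(Z)$ is unchanged if $p,q\in Z$. For every other $Z$, it changes by at least $-1+(1+\tau)=\tau$. So the new value of $R_\tau(A)$ is at least $\min\{R_\tau(A+p),\,R_\tau(A)+\tau\}$. Both claims follow. ∎

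A block is *heavy* if its items have total capped value greater than $5/2$. If a block $\{e,f\}$ has $|e|\ge3$, then (1) gives $v(e\cup f)=v(e)+v(f\setminus e)<\frac32+1$. A heavy block therefore has exactly three items. Its bundles are
$$\{a,b\}\ \text{ for an end }x,\qquad \{b,c\}\ \text{ for the other end }y,$$
and
$$v_a,\ v_b,\ v_c>\tfrac52-2\theta=\tfrac34-4\gamma. \tag{4}$$

Let $Q$ be such a block. Let $O$ be a set of items outside $W_0$ that the state does not use, with $v(O)<1$. Let $e\subseteq O+a$ be a bundle of a player $p$, so that $a\in e$. We define two operations.

- A *split* replaces $Q$ by the two plain bundles $\{b,c\}$ for $y$ and $e$ for $p$.
- A *swap* replaces $Q$ by the block formed by $\{a,b\}$ for $x$ and $e$ for $p$. It leaves $c$ unused.

If $O+c$ contains a bundle of $p$, the *mirror split* is the split with the roles of $(x,a)$ and $(y,c)$ exchanged. A split or mirror split is *successful* if it yields a state, is safe, and increases every $\Psi_t(\emptyset)$ by at least $1$.

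**Lemma 6.** Suppose that $p$ and $y$ are $0$-active.

1. If $R_0(\{p,y\})=\nu+2$ and $y$ is the holder of $Q$, then the split is successful without changing any other holder.
2. If $R_0(\{p,y\})=\nu+1$, then one of the following holds after a suitable change of holders:
   - (i) the split is successful, and the new function $R_0$ is $A\mapsto R_0(A+y)$;
   - (ii) the swap is safe and leaves every $R_t$ unchanged.

   If $O+c$ also contains a bundle of $p$, then (i) holds for the split or for the mirror split.

*Proof.* Let $R_t^-$ denote the function $R_t$ after $Q$ is deleted. Then
$$R_t(A)=\min\{R_t^-(A+x+y),\ R_t^-(A)+1+t\}. \tag{5}$$
By (3), this gives $R_0(A+y)=R_0^-(A+x+y)$.

Since $y$ is active, $R_0^-(\{x,y\})=\nu+1$. Then (5) forces $R_0^-(\emptyset)=\nu-1$. Since $p$ is active, (5) also gives $R_0^-(\{p\})\ge\nu$. Let $\mathcal N$ be the matroid with rank function $R_0^--(\nu-1)$. We have shown that $\{x,y\}$ is independent in $\mathcal N$ and that $p$ is not a loop of $\mathcal N$.

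Suppose for the moment that $\{y,p\}$ has rank $2$ in $\mathcal N$. By (3), $r(I+y+p)=|I|+2$, so the split yields a state. The new value of $R_t(A)$ is
$$R_t^-(A+y+p)\ge R_t^-(A+x+y)-1\ge R_t(A)-1,$$
and $\nu$ increases by $1$. So every $\Psi_t(A)$ increases by at least $1$, and the split is successful provided that $(*)$ is preserved.

In part 1, $\{x,y,p\}$ has rank $3$ in $\mathcal N$, so the previous paragraph applies. The holder $y$ joins $I$, so $(*)$ is preserved.

In part 2, $\{x,y\}$ spans $p$ in $\mathcal N$. There are two cases.

*The set $\{y,p\}$ has rank $2$ in $\mathcal N$.* It then has the same $\mathcal N$-span as $\{x,y\}$. After the split, the new value of $R_0(A)$ is thus $R_0^-(A+x+y)=R_0(A+y)$. To restore $(*)$, apply Lemma 4(2) to the state without $Q$, with $A=\{y,p\}$ and $A'=\{x\}$. This gives (i).

*The set $\{y,p\}$ has rank $1$ in $\mathcal N$.* Then $p$ and $y$ span each other in $\mathcal N$, and $p\ne x$. Lemma 4(1) gives $R_t^-(A+x+p)=R_t^-(A+x+y)$ for all $A$ and $t$. By (5), the swap leaves every $R_t$ unchanged. If $x$ was the holder, it stays the holder. Otherwise make $p$ the holder, and restore $(*)$ by Lemma 4(2) with $A=\{p\}$ and $A'=\{y\}$. This gives (ii).

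In the second case, $\{x,p\}$ has rank $2$ in $\mathcal N$. The argument of the first case therefore applies to the mirror split. ∎

### Expanding states

For $s>0$, a state is *$s$-expanding* if
$$r(I\cup\partial Y)\ge|I|+(1+s)|Y|\qquad\text{for all }Y\subseteq X.$$
By (2), this is equivalent to $R_s(\emptyset)=|I|+(1+s)|X|$. Such a state is also expanding for every smaller parameter, and it has $\nu=|I|+|X|$.

**Lemma 7.** Let the state be $s$-expanding, let $t=\xi s$, and suppose $R_t(A)\le R_t(\emptyset)+g$. Then at most $2g/s$ blocks have an end in $A$, and $r(A)\le|I|+5g/s$.

*Proof.* Let $Z\supseteq A$ attain $R_t(A)$. A block with one end in $Z$ has both ends there, since otherwise adding the other end would decrease $\varphi_t$. Let $Y$ be the set of these blocks. Then
$$|I|+(1+s)|Y|\le r(I\cup Z)\le|I|+(1+t)|Y|+g .$$
Hence $|Y|\le g/(s-t)\le 2g/s$. The right-hand inequality now gives the bound on $r(A)$. ∎

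We next show how to prune a state $\mathcal S$ to an expanding one. Take the allocation $M$ from Lemma 3. Call a block *used* if $M$ uses one of its bundles, and make the owner of that bundle its holder.

For a set $X'$ of used blocks, define the state $\mathcal S[X']$ as follows. Keep the blocks of $X'$, replace every other used block by its holder's bundle as a plain bundle, and delete the unused blocks. This state satisfies $(*)$ and has the same $\nu$ as $\mathcal S$.

Build a chain $X_0\subseteq X_1\subseteq\cdots$ greedily. To obtain $X_j$, start from $X_{j-1}$, where $X_{-1}=\emptyset$. Add used blocks one at a time for as long as some addition keeps $\mathcal S[X_j]$ $\xi^j$-expanding.

**Lemma 8.** Let $l\le j$ and $t=\xi^l$. Both $\mathcal S$ and $\mathcal S[X_j]$ have $R_t(\emptyset)=\nu+t|X_l|$.

*Proof.* The formula holds for $\mathcal S[X_l]$, because that state is $t$-expanding. Deleting a block, or replacing it by one of its bundles, never increases $\varphi_t$. So the value for $\mathcal S[X_j]$ lies between the values for $\mathcal S[X_l]$ and $\mathcal S$. It remains to prove the upper bound for $\mathcal S$.

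Let $Z$ be the set of $t$-inactive players of $\mathcal S[X_l]$. It contains all owners of plain bundles of that state. We claim that it contains both ends of every block $Q\notin X_l$ of $\mathcal S$. Suppose instead that an end $p$ of $Q$ is $t$-active.

- If $Q$ is used, inserting the bundle of $p$ produces $\mathcal S[X_l+Q]$. By Lemma 5 this state is $t$-expanding, contrary to the choice of $X_l$.
- If $Q$ is unused, making the bundle of $p$ plain increases $\nu$, since $p$ is also $0$-active. This gives an allocation extracted from $\mathcal S$ that is larger than $M$, a contradiction.

So $\varphi_t(Z)$ has the same value in $\mathcal S$ as in $\mathcal S[X_l]$, namely $\nu+t|X_l|$. ∎

## 4. One round

A round starts from an $s$-expanding state with $|I_0|\le\nu<|I_0|+\xi k$. Put
$$t=\xi s,\qquad N=k+|X|.$$
The round will increase $\Psi_t(\emptyset)$ by at least $2\eta tN$.

Write $\bar I$ and $\bar R$ for $I$ and $R_t$ at the start of the round. Since $\nu=|\bar I|+|X|$ at that time,
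$$(1-\xi)N\le r(P)-|\bar I|\le N. \tag{6}$$
The blocks do not change until the final step of the round. In each heavy block, fix the names $a,b,c,x,y$ so that $y$ is the holder at the start.

### Requests

The round maintains a list of *requests*, initially empty. Each request has a *reserved set* $E$ of items, a first player $p$ and a second player $p'$. There are three kinds.

- **Ordinary request.** Here $p=p'$, and $E\subseteq D_p$ is minimal with $v(E)\ge1+\gamma$.
- **Twin probe** on a heavy block. Here $p=p'$ desires both $a$ and $c$. The set $O\subseteq D_p$ is minimal with $\min\{v_a,v_c\}+v(O)\ge1+\gamma$, and $E=O$.
- **Pair probe** on a heavy block. Here $p$ desires $a$ and $p'$ desires $c$. The disjoint sets $O\subseteq D_p$ and $O'\subseteq D_{p'}$ are minimal with
$$v_a+v(O)\ge1+\gamma,\qquad v_c+v(O')\ge1+\gamma.$$
One item $w\in O'$ is chosen as the *spare item*, and $E=O\cup(O'-w)$.

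By (1) and (4), the set $O$ of a probe is a single item or has value below $\frac12+10\gamma$. Using (1) and minimality for the other sets, we obtain
$$v(O)<1,\qquad z(O)\le\theta,\qquad z_c+z(O'-w)<1+\gamma,\qquad z(E)\le2\theta\ \text{ for ordinary requests}. \tag{7}$$
Every reserved set is nonempty and has value below $2$.

A *blocker* is a plain bundle that meets a reserved set. When a request is added, consider each unlocked plain bundle whose reserved items now have total value at least $\beta$. That bundle becomes *locked* and is *assigned* to the new request.

An item is *unavailable* if it lies in $W_0$, in a block, in a reserved set or in a locked plain bundle. It is also unavailable if it is already the spare item of $1/\xi$ probes. A request may be added under the following conditions.

1. Its reserved items, and its spare item if it has one, are available.
2. If it is a probe, its block has no probe yet.
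3. After the addition, for every $A\subseteq P$,
$$\bar R(A)-\bar R(\emptyset)\ge t\,m_1(A)\quad\text{and}\quad \bar R(A)-\bar R(\emptyset)\ge t\,m_2(A). \tag{8}$$
Here $m_1(A)$ counts the requests whose first player is in $A$, and $m_2(A)$ counts those whose second player is in $A$.

In polynomial time we can find an addable request or decide that there is none. Enumerate the players and the block, and check (8) by submodular minimization. Disjoint sets $O,O'$ can be found by dynamic programming over their two values, since all values are multiples of $\gamma/n$.

An item of a request's reserved set is *foreign* if it lies in a plain bundle that is not assigned to that request. The locking rule ensures that
$$\text{the foreign items in any one blocker have total value below }\beta. \tag{9}$$

A request is *ready* if its foreign items have total value at most $\gamma/2$ and, in addition:

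- for an ordinary request, at most one current plain bundle is assigned to it;
- for a probe, no current plain bundle is assigned to it.

### The procedure

Let $m$ be the current number of requests, and put $U=N+m$. Repeat the following steps.

1. If $|I|\ge|\bar I|+\varepsilon N$, end the round. Otherwise, if at least $\varepsilon U$ requests are ready, perform the conversion of Section 6 and end the round.
2. Tentatively add requests until no more can be added. If at least $\varepsilon U$ were added, where $U$ has its value from before this step, keep them and return to Step 1. Otherwise undo these additions and the locks they caused.
3. Let $B$ be the set of owners of blockers. Let $W$ be the union of $W_0$, the blocks, the reserved sets and the blockers. Compute
$$I'=\mathrm{Augment}(W,\ I\setminus B).$$
Extend $I'$ by a maximal subset of $B\setminus I'$ that keeps it independent. The added players retain their old bundles, with their locks and assignments. The result is the new $I$.

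The allocation $I\setminus B$ avoids $W$. The new $I$ spans the old one, so Step 3 is safe. It creates no new blockers, because $I'$ avoids $W$.

## 5. The recursive calls are legal

**Lemma 9.** If the absolute constant $\xi$ is small enough, then every call in Step 3 is legal, and its deficiency $k'=r(P)-|I|+|B|$ satisfies
$$k'\ge(1+\gamma/3)N\qquad\text{and}\qquad k'\ge U/2 .$$

*Proof.* The constants in $O(\cdot)$ below do not depend on $\xi$. By (6) and Step 1,
$$(1-2\xi)N+|B|\le k'\le N+|B|. \tag{10}$$

**Most requests have enough blockers.** Call a request *bad* if it is ready or if its foreign items have value above $\gamma/2$. Call it *good* otherwise. By Step 1 and (9), the number of bad requests is at most
$$\varepsilon U+2\beta|B|/\gamma=\varepsilon U+2\xi|B|.$$
A good ordinary request has at least two assigned blockers, and a good probe has at least one. Hence $m\le\varepsilon U+(1+2\xi)|B|$. With (10), this gives $U\le2k'$ for small $\xi$. In particular, there are $O(\xi k')$ bad requests.

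**The extended list.** Consider the list at the end of the tentative additions in Step 2. No request can be added to it. It has fewer than $\varepsilon U$ tentative requests, and $\hat m=O(k')$ requests in total.

Let $\hat W$ consist of $W$ and all items that are unavailable for this extended list. The set $\hat W\setminus W$ is covered by:

- the tentative reserved sets, of total value at most $2\varepsilon U$;
- the newly locked bundles that were not already blockers, of which there are at most $2\varepsilon U/\beta=2\xi U$;
- at most $\xi\hat m$ items that are each the spare item of $1/\xi$ probes.

Thus $z(\hat W\setminus W)=O(\xi k')$.

For $l=1,2$ and the extended list, the function $\bar R(A)-\bar R(\emptyset)-t\,m_l(A)$ is nonnegative and submodular, and its values are multiples of $t$. Let $Z_l$ be the largest set on which it vanishes. Condition (8) does not prevent any request whose players lie outside $Z_1\cup Z_2$.

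By submodularity, $\bar R(Z_1\cup Z_2)\le\bar R(\emptyset)+2t\hat m$. Lemma 7 then gives $r(Z_1\cup Z_2)\le|\bar I|+10\xi\hat m$. Put $G=B^*\setminus(Z_1\cup Z_2)$. Since $B^*$ is a basis, (6) yields
$$|G|\ge N-O(\xi k'). \tag{11}$$

Let $p\in G$. No ordinary request can be added for $p$, so $v(C_p\setminus\hat W)<1+\gamma$. Hence $v(C_p\cap\hat W)>\frac{11}4-2\gamma$. If at least three items of $C_p\cap \hat W$ have value above $\theta$, its capped value is at least $3\theta>h$. Otherwise capping loses at most $2(1-\theta)=\frac14-4\gamma$. In both cases,
$$z(C_p\cap\hat W)\ge h\qquad(p\in G). \tag{12}$$

**Marked items.** We mark one item in each heavy block that has no probe in the extended list.

If $a$ or $c$ lies outside $\bigcup_{p\in G}C_p$, mark such an item. Otherwise $a\in C_p$ and $c\in C_{p'}$ for some $p,p'\in G$. The two inequalities
$$v_a+v(C_p\setminus\hat W)\ge1+\gamma,\qquad v_c+v(C_{p'}\setminus\hat W)\ge1+\gamma$$
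cannot both hold. If $p=p'$, they would allow a twin probe. If $p\ne p'$, they would allow a pair probe, because $C_p$ and $C_{p'}$ are disjoint. Mark one of $a,c$ whose inequality fails.

Let $\Gamma$ be the set of marked items. If $p\in G$ and $C_p$ contains a marked item, then (4) gives $v(C_p\setminus \hat W)<\frac14+5\gamma$. Since $z_i\ge\theta v_i$ for every item,
$$z(C_p\cap\hat W)\ge\theta\big(\tfrac72-6\gamma\big)>\lambda h\qquad(p\in G,\ C_p\cap\Gamma\ne\emptyset). \tag{13}$$

**An inequality for each player.** Let $V=\hat W\setminus W_0$. For $p\in B^*$, put
$$\alpha_p=\min\{h,z(C_p\cap W_0)\},\qquad \sigma_p=z(C_p\cap V),\qquad \mu_p=z(C_p\cap\Gamma)\le\sigma_p .$$
The contribution of $p$ to $L(\hat W)$ is $\ell_p=\min\{h,\alpha_p+\sigma_p\}$. We claim that
$$\ell_p+(\lambda-1)\big(h\,\mathbf 1_{p\in G}+\mu_p\big)\le\lambda(\alpha_p+\sigma_p). \tag{14}$$

- If $p\notin G$, use $\ell_p\le\alpha_p+\sigma_p$ and $\mu_p\le\sigma_p$.
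- If $p\in G$ and $\mu_p=0$, use $\ell_p=h\le\alpha_p+\sigma_p$, which follows from (12).
- If $p\in G$ and $\mu_p>0$, it suffices to show $\lambda h\le\lambda\alpha_p+\sigma_p$. This is clear when $\alpha_p=h$. Otherwise $\alpha_p+\sigma_p=z(C_p\cap\hat W)$, and (13) applies.

Give each marked item of $V$ the *cost* $z_i$, and each unmarked item of $V$ the cost $\lambda z_i$. Summing (14) over $B^*$ gives
$$L(\hat W)+(\lambda-1)h|G|\le\lambda L(W_0)+\operatorname{cost}(V). \tag{15}$$

**Bounding the cost.** The set $\hat W\setminus W$, the reserved sets of bad requests, and the blocks whose probes are bad or tentative have total cost $O(\xi k')$.

We divide the rest of $V$ into groups. From a blocker we count only the items outside the reserved sets. They form a proper subset of a bundle, so their value is below $1$. Give each block an allowance of $\lambda h-2\gamma=2.925034$, and each blocker an allowance of $h-2\gamma=2.5$. By (7), the groups satisfy the following bounds.

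| Group | Cost at most | Allowance |
|---|---|---|
| A block that is not heavy | $\frac52\lambda=2.925$ | $2.925034$ |
| A heavy block with a marked item | $(2\lambda+1)\theta=2.923168$ | $2.925034$ |
| A heavy block, its good probe, and one assigned blocker | $\lambda(3\theta+2+\gamma)=5.412069$ | $5.425034$ |
| A good ordinary request and two assigned blockers | $\lambda(2\theta+2)=4.387968$ | $5$ |
| Any remaining blocker | $\lambda=1.17$ | $2.5$ |

In the third row, each of $a$, $b$ and $O$ has capped value at most $\theta$. The item $c$, together with $O'-w$ for a pair probe, contributes at most $1+\gamma$. The blocker contributes at most $1$.

Every group is within its allowance, so
$$\operatorname{cost}(V)\le(\lambda h-2\gamma)|X|+(h-2\gamma)|B|+O(\xi k').$$
Substitute this bound, (11), and $L(W_0)\le(h-\gamma)k$ into (15). Using $N=k+|X|$ and then (10), we get
$$L(\hat W)\le(h-\lambda\gamma)k+(h-2\gamma)(|X|+|B|)+O(\xi k')\le(h-\lambda\gamma)k'+O(\xi k').$$
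On the other hand, (11) and (12) give $hN\le L(\hat W)+O(\xi k')$.

Since $\lambda>1$, we can fix $\xi$ so small that both $L(\hat W)$ and $hN$ are at most $(h-\gamma)k'$. The bound on $hN$ gives $k'\ge(1+\gamma/3)N>0$. The bound on $L(\hat W)\ge L(W)$ shows that the call is legal. ∎

## 6. A round makes progress

We now describe the conversion in Step 1. At least $\varepsilon N$ requests are ready when it begins.

**Trimming.** Keep only the ready requests, and delete the foreign items from their sets $E$, $O$ and $O'$. If a spare item has value below $\gamma/2$, delete it from its set $O'$ as well. That probe then has no spare item.

The *offer* of an ordinary request is $E$, and the offer of a pair probe is $O'+c$. A twin probe has no offer. After trimming, the following hold.

- Every offer is desired by the request's second player, has value at least $1$, and meets at most one plain bundle.
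- The state uses no item of a probe's set $O$, and $O+a$ contains a bundle of the probe's first player. For a twin probe, so does $O+c$.

**Removing conflicts.** Label each request by the plain bundle that its offer meets. If there is none, label it by its spare item. If it has neither, give it a label of its own.

A plain bundle is assigned to at most one request. It contains at most $4/\gamma$ of the remaining spare items, and each of these belongs to at most $1/\xi$ probes. So every label occurs at most $5/(\gamma\xi)$ times. Keep one request for each label.

Next, draw an arc from each kept probe to the kept request, if any, whose reserved set contains the probe's spare item. This digraph has no loops and has out-degree at most one, so it is 3-colourable. Keep a largest colour class.

At least $\gamma\xi\varepsilon N/15=10\eta N$ requests remain. Their reserved sets, enlarged by their spare items, are pairwise disjoint. No plain bundle meets two of their offers. Consequently, processing one of them below does not affect the items, the block or the plain bundle involved in another.

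**Processing.** Activity always refers to the current state.

*Phase 1.* While some unprocessed probe has $p$ and $y$ both $0$-active and $R_0(\{p,y\})=\nu+2$, split its block. Lemma 6(1) applies, because no holder changes during this phase. Afterwards, discard every unprocessed probe for which $p$ or $y$ is $0$-inactive.

*Phase 2.* In every probe still unprocessed, $p$ and $y$ now span each other in the matroid with rank function $R_0-\nu$. While such a probe has a $0$-active $p$, apply Lemma 6(2) to it. For a twin probe, use a split or a mirror split.

Each of these operations either leaves the matroid unchanged or contracts one element of it. So $p$ and $y$ continue to span each other in the other unprocessed probes, and Lemma 6(2) remains applicable. Afterwards, discard the unprocessed probes.

*Phase 3.* Consider the ordinary requests and the pair probes that led to a swap. Their offers avoid $W_0$ and all blocks, since each swap released its item $c$. While one of these requests has a $t$-active second player, insert a bundle from its offer by Lemma 5 and remove the request. Discard the requests that remain.

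**Lemma 10.** Every operation in a round is safe. A completed round increases $\Psi_t(\emptyset)$ by at least $2\eta tN$.

*Proof.* Safety of Step 3 was noted in Section 4, and Lemmas 5 and 6 cover the conversion. Let $g$ be the total increase of $\Psi_t(\emptyset)$ during the round.

Suppose first that the round ends because $d=|I|-|\bar I|\ge\varepsilon N$. The blocks are unchanged, and $I$ spans $\bar I$. By expansion at the start of the round, every $Y\subseteq X$ satisfies
$$r(I\cup\partial Y)+|X\setminus Y|\ge|\bar I|+|X|+\max\{d-|Y|,\ s|Y|\}\ge|\bar I|+|X|+sd/2 .$$
By (2), $\nu$ has increased by at least $sd/2$. Since $R_t(\emptyset)$ has not decreased, $g\ge sd\ge2\eta tN$.

Now suppose that the round ends with a conversion. At any moment, let $A$ be the set of $t$-inactive players. Then $\Psi_t(A)=\Psi_t(\emptyset)$ at that moment. Since the start of the round, $\Psi_t(A)$ has not decreased, and $\Psi_t(\emptyset)$ has increased by at most $g$. Therefore
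$$\bar R(A)\le\bar R(\emptyset)+g .$$
By (8), at most $g/t$ requests have their first player in $A$, and at most $g/t$ have their second player in $A$. By Lemma 7, at most $2g/s\le g/t$ probes have $y\in A$. By Lemma 4, $A$ contains all $0$-inactive players.

Apply these bounds at the end of each phase. Phase 1 discards at most $2g/t$ requests, and each of the other phases discards at most $g/t$.

Every request that is not discarded causes a successful split, a successful mirror split or an insertion. Each of these increases $\Psi_t(\emptyset)$ by at least $t$, so there are at most $g/t$ such requests. Altogether $10\eta N\le5g/t$. ∎

## 7. The procedure Augment and its running time

Start from the state with $I=I_0$ and no blocks. While $\nu<|I_0|+\xi k$, perform the following iteration.

1. Compute the chain $X_0\subseteq X_1\subseteq\cdots$ of Section 3 for the current state $\mathcal S$. Stop at the least $j\ge0$ such that
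$$k+|X_{j+1}|<(1+\eta)^{j+1}k. \tag{16}$$
Call $j$ the *index* of the iteration.
2. Replace the state by $\mathcal S[X_j]$, and run a round with $s=\xi^j$.

When the loop ends, return the allocation from Lemma 3. It has all the properties required in Theorem 2. The value $\nu$ never decreases, so every round starts under the assumptions of Section 4. It remains to bound the running time.

Since $|X|\le n$, every index is $O(\eta^{-1}\log n)$. By the minimality of $j$, a round of index $j$ has
$$N=k+|X_j|\ge(1+\eta)^jk. \tag{17}$$

**Calls within one round.** For $l\ge0$, let *epoch $l$* be the part of the round during which Step 2 has kept its additions exactly $l$ times. In this epoch $U\ge(1+\varepsilon)^lN$. By Lemma 9, every recursive call in it has deficiency
$$k'\ge\kappa_lN,\qquad\text{where}\quad \kappa_l=\max\{1+\gamma/3,\ (1+\varepsilon)^l/2\}.$$

After Step 3, the players of $I$ who do not own blockers are exactly those of $I'$. So the deficiencies of consecutive calls in one epoch shrink by a factor of $1-\xi$ or better. Reserved sets are nonempty and disjoint, so there are at most $n+1$ epochs. Hence a round ends after polynomially many steps. Moreover, for every $C\ge1$,
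$$\sum_{\text{calls in the round}}(N/k')^C\le\frac1\xi\sum_{l\ge0}\kappa_l^{-C}. \tag{18}$$

**Lemma 11.** One execution of $\mathrm{Augment}$ has at most $8/(\eta\xi^{j+1})$ iterations of index at most $j$.

*Proof.* Let $t=\xi^{j+1}$. Consider two iterations of index $j$ with only iterations of larger index between them. Let $\nu_1$ and $\nu_2$ be the values of $\nu$ at their starts.

By Lemma 10 and (17), the first iteration ends with
$$\Psi_t(\emptyset)\ge3\nu_1+t|X_j|+2\eta tN\ge3\nu_1+t\big((1+\eta)^{j+1}k-k\big)+\eta tk .$$
By Lemmas 8 and 10, iterations of index at least $j+1$ do not decrease $\Psi_t(\emptyset)$. By Lemma 8 and (16), the second iteration starts with
$$\Psi_t(\emptyset)<3\nu_2+t\big((1+\eta)^{j+1}k-k\big).$$
Hence $\nu_2-\nu_1>\eta tk/3$. Since $\nu$ increases by at most $k$ in total, there are at most $3/(\eta t)$ such pairs of iterations.

Let $S_j$ be the number of iterations of index at most $j$, with $S_{-1}=0$. At most $S_{j-1}$ pairs of consecutive index-$j$ iterations are separated by an iteration of smaller index. Therefore
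$$S_j\le2S_{j-1}+1+\frac3{\eta\xi^{j+1}}.$$
The lemma follows by induction, using $\xi\le1/4$. ∎

Indices are at most a constant times $\log n$. By Lemma 11, each execution of $\mathrm{Augment}$ therefore terminates and does polynomial work outside its recursive calls.

Finally, we bound the size of the recursion tree. By (17), (18) and Lemma 11, the direct recursive calls of one execution satisfy
$$\sum_{\text{calls}}(k/k')^C\le\Bigg(\sum_{j\ge0}\frac{8}{\eta\,\xi^{j+1}(1+\eta)^{jC}}\Bigg)\Bigg(\frac1\xi\sum_{l\ge0}\kappa_l^{-C}\Bigg).$$
As $C\to\infty$, the first factor tends to $8/(\eta\xi)$ and the second tends to $0$. Fix an absolute constant $C$ for which the product is at most $1/2$.

Give each node of the recursion tree the weight $\tilde k^{-C}$, where $\tilde k$ is its deficiency. The children of a node have at most half its weight in total, so the whole tree has weight at most $2$. Every node has weight at least $n^{-C}$. Hence the tree has at most $2n^C$ nodes, and the total running time is polynomial. This proves Theorem 2, and with it Theorem 1. ∎
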